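# Doubly transitive codes achieve capacity on the Gaussian channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sequence of doubly transitive binary linear codes achieves capacity, under bitwise decoding, on the binary-input Gaussian channel. The same holds for every symmetric log-concave additive noise, with or without known fading. This covers BCH codes and quadratic residue codes, and the proof extends to all cyclic codes of prime length. Symmetry alone was previously known to imply capacity only on the erasure channel. We use the weak base case of Abbe and Sandon, with a new boosting step that needs no nested structure in the code.

## 1. Introduction

We write a binary linear code multiplicatively, as a subgroup $C\le\{\pm1\}^n$. Let $P_b(C,W)$ be its average bit error probability under bitwise maximum a posteriori decoding on a channel $W$.

Kudekar, Kumar, Mondelli, Pfister, Şaşoğlu and Urbanke [7] proved that doubly transitive codes have $P_b\to0$ at all rates below capacity on the erasure channel. Kumar, Calderbank and Pfister [8] weakened the symmetry hypothesis. It has remained open whether symmetry alone suffices on any channel that makes errors. To our knowledge, the best previous results are of two kinds.

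* **With nesting.** Reed–Muller codes achieve capacity on all binary memoryless symmetric channels. This is due to Reeves and Pfister [12] for bit error and to Abbe and Sandon [1] for block error. Pfister and Reeves [11] extend it to nested sequences of doubly transitive codes. These proofs puncture the code to shorter codes of almost the same rate. No such property is known for BCH or quadratic residue codes.
* **Without nesting.** Hązła, Samorodnitsky and Sberlo [4] transfer erasure performance to other channels. Their method reaches rates below $1-\log_2(1+Z)$, where $Z$ is the Bhattacharyya parameter. On the Gaussian channel this is half of capacity at low signal-to-noise ratio (SNR). At rate $1/2$ it requires 2.46 dB, against a Shannon limit of 0.19 dB. Kougang-Yombi and Hązła [6] improve the bound for codes of linear distance.

### Results

A **log-concave channel** maps $X\in\{\pm1\}$ to $(\tau,\tau X+N)$. Here $\tau\ge0$ is a random gain, $N$ has an even log-concave density $\varphi$, and $\tau,N,X$ are independent. Examples are the Gaussian, Laplace and logistic channels, and Rayleigh fading. Uniform noise gives the erasure channel.

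For a code with a transitive permutation group, let $\operatorname{orb}(C)$ be the smallest size of an orbit, in $\{2,\dots,n\}$, of the stabilizer of coordinate 1. Doubly transitive codes have $\operatorname{orb}(C)=n-1$.

**Theorem 1.** *Let $W$ be a log-concave channel. Let $C_n$ be transitive binary linear codes with $\operatorname{orb}(C_n)\to\infty$ and $\limsup\operatorname{rate}(C_n)<\operatorname{Cap}(W)$. Then $P_b(C_n,W)\to0$.*

**Corollary 2.** *On every log-concave channel, the following codes have vanishing bit error probability at all rates below capacity, as the length grows:*

* *affine-invariant codes and primitive narrow-sense BCH codes;*
* *quadratic residue codes and their extensions;*
* *all binary cyclic codes of prime length.*

*In each case a subcode of codimension $o(n)$ has vanishing block error probability.*

**Corollary 3.** *Let $0<p<1/2$, and let $\mathrm G_p$ be the binary-input Gaussian channel with SNR $\frac12(1-2p)\ln\frac{1-p}p$. Transitive binary linear codes with $\operatorname{orb}(C_n)\to\infty$ and $\limsup\operatorname{rate}(C_n)<\operatorname{Cap}(\mathrm G_p)$ have vanishing bit error probability on the binary symmetric channel $\mathrm{BSC}(p)$.*

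As $p\to1/2$, this rate is a $1-o(1)$ fraction of the capacity of the BSC. The bound of [4] gives a fraction $1/2+o(1)$.

**What is not proved.** The BSC is not log-concave, and the exact capacity statement for it remains open. We obtain no rate of convergence, and so no block error statement for the BCH codes themselves.

### Method

We take our base case from Abbe and Sandon [1]. An entropy argument gives a decoder that only slightly beats guessing. Like us, they view it as a function of the noise and constrain its Fourier expansion by symmetry. They boost it by aggregating many looks at the received word.

Their looks are restrictions to subspaces, which is where they use the structure of Reed–Muller codes. Our looks are random degradations of the whole word. The average $g$ over all looks has its Fourier weight on low degrees. We show that it cannot tell the sent codeword from a posterior sample, in three steps.

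1. By symmetry, $g$ is asymptotically a function of independent Gaussian statistics of the noise (Section 4).
2. These statistics have the same *gradients* whether the noise is measured from the sent codeword or from the posterior sample (Sections 5 and 6).
3. A Poincaré inequality (Section 3) then shows that they have the same *values*.

But $g$ changes sign if the two codewords differ in the target bit. So they agree there.

## 2. A smooth weak decoder

Fix $R$ with $\limsup\operatorname{rate}(C_n)<R<\operatorname{Cap}(W)$. We may assume that each code is nontrivial and has rate at most $R$. By transitivity, each coordinate of a uniform codeword $X$ is then uniform. We usually omit the index $n$.

Write outputs as $y=(\tau,s)$, and put $-y=(\tau,-s)$. Choose a finite partition of the output space, with cells permuted by $y\mapsto-y$, that retains mutual information greater than $R$. For $\eta\in(0,1)$ define two degradations.

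* $W_1$ keeps the output $(\tau,s)$ with probability $e^{-\eta s^2/2}$. Otherwise it outputs an erasure $*$, where $-*=*$.
* $W_2$ is $W_1$ followed by a random quantizer $Q$. With probability $\eta$, and always on input $*$, the quantizer outputs $*$. Otherwise it adds $N(0,\eta^2)$ noise to $s$ and outputs the cell of the result.

As $\eta\to0$, the transition probabilities of $W_2$ tend to those of the partitioned channel. Fix $\eta$ with $\operatorname{Cap}(W_2)>R$. It suffices to prove Theorem 1 for $W_1$.

Let $\mu$ be the output law of $W_1$ on input $+1$, and let $\mathcal S$ be the span of the finitely many functions $y\mapsto Q(b\mid y)$. This space contains $1$ and is closed under reflection. Its elements are bounded and have bounded $s$-derivatives, which we set to zero at $*$. They are also real-analytic in $s$. Hence reflection and differentiation remain well defined when we regard $\mathcal S$ as a subspace of $L^2(\mu)$.

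Fix an orthonormal basis $1,\psi_1,\dots,\psi_q$ of $\mathcal S$. Since $\operatorname{Cap}(W_2)>0$, some function $Q(b\mid y)-Q(b\mid-y)$ has nonzero mean. So there is $\omega\in\mathcal S$ with
$$\omega(-y)=-\omega(y),\qquad \mathbb E_\mu\,\omega=1.\tag{1}$$

From now on $Y\sim\mu^{\otimes n}$. For $h\in\mathcal S^{\otimes n}$, let $h^{(m)}$ be its degree-$m$ part in the product basis. Call $h$ **covariant** if
$$h(cy)=c_1h(y)\qquad\text{for all }c\in C.$$

**Lemma 4.** *There are constants $\varepsilon>0$ and $\rho<1$, and covariant functions $g=g_n\in\mathcal S^{\otimes n}$, such that $\mathbb Eg\ge\varepsilon$ and $\|g^{(m)}\|_2\le\rho^m$ for all $m$. Moreover, $g$ does not depend on $y_1$ and is invariant under the stabilizer of coordinate 1.*

*Proof.* We start with the base case of [1]. Send a uniform codeword $X$ through $W_2$, obtaining $\tilde Y$. Let $f=\mathbb E[X_1\mid\tilde Y_{\sim1}]$, where $\tilde Y_{\sim1}$ omits coordinate 1, and put $f=0$ at points of probability zero. The chain rule and transitivity give
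$$nR\ge I(X;\tilde Y)\ge n\big(H(\tilde Y_1\mid\tilde Y_{\sim1})-H(\tilde Y_1\mid X_1)\big)\ge n\big(\operatorname{Cap}(W_2)-I(X_1;\tilde Y_{\sim1})\big).$$
Binary entropy satisfies $h_2(\frac{1+u}2)\ge1-u^2$, so $I(X_1;\tilde Y_{\sim1})\le\mathbb Ef^2$. Linearity of the code makes $f$ covariant. Therefore
$$\mathbb E[f\mid X=\mathbf 1]=\mathbb E[X_1f]=\mathbb Ef^2\ge\operatorname{Cap}(W_2)-R=:\varepsilon .$$

Let $g(y)$ be the average of $f$ over independent quantizations of $y_1,\dots,y_n$. It inherits the symmetries of $f$, and $\mathbb Eg\ge\varepsilon$.

In one coordinate, averaging over $Q$ preserves means. It multiplies variances by at most $1-\eta$, because $Q$ ignores its input with probability $\eta$. Tensorizing and using $|f|\le1$ gives $\|g^{(m)}\|_2\le(1-\eta)^{m/2}$. ∎

## 3. A Poincaré inequality for two codewords

Given $Y$, draw $c\in C$ from the posterior distribution for the uniform prior. The decoder that outputs $c_1$ has the same error probability for every sent codeword. It therefore suffices to prove
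$$\mathbb P(c_1=-1)\to0.\tag{2}$$
Write $\nabla$ for the gradient in $(s_1,\dots,s_n)$.

**Lemma 5.** *The pairs $(c,Y)$ and $(c,cY)$ have the same law. For every $U\in\mathcal S^{\otimes n}$,*
$$\mathbb E\big(U(Y)-U(cY)\big)^2\le\eta^{-1}\,\mathbb E\big|\nabla U(Y)-c\,(\nabla U)(cY)\big|^2 .$$

*Proof.* Let $w$ be the transition density of $W_1^{\otimes n}$. An unerased coordinate contributes the factor $\varphi(s_j-\tau_jx_j)e^{-\eta s_j^2/2}$. The joint density of $(c,Y)$ is
$$\frac{w(y\mid\mathbf 1)\,w(y\mid c)}{\sum_{x\in C}w(y\mid x)}.$$
It is invariant under $y\mapsto cy$, since $w(cy\mid x)=w(y\mid cx)$ and $c^2=\mathbf 1$.

Condition on $c$, the erasure pattern, the observed gains, and all $Y_j$ with $c_j=1$. What remains is $s=(s_j)_{j\in\Lambda}$, where $\Lambda$ is the set of unerased coordinates with $c_j=-1$. For some constants $\lambda_x\ge0$, its density is proportional to
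$$e^{-\eta|s|^2/2}\Big(\sum_{x\in C}\lambda_x\prod_{j\in\Lambda}\frac1{\varphi(s_j+\tau_jx_j)}\Big)^{-1}$$
on the box where all $\varphi(s_j\pm\tau_j)$ are positive. It vanishes outside this box.

Each product is log-convex, and sums of log-convex functions are log-convex. So the density is $e^{-\eta|s|^2/2}$ times a log-concave function. By the Brascamp–Lieb inequality [2], every such density satisfies $\operatorname{Var}\phi\le\eta^{-1}\mathbb E|\nabla\phi|^2$.

Apply this to $\phi=U(y)-U(cy)$. The map $y\mapsto cy$ fixes the conditioning, preserves the conditional law and negates $\phi$. So $\phi$ has conditional mean zero. Averaging over the conditioning proves the lemma. ∎

This is the only use of log-concavity.

## 4. Gaussian coordinates

This section is a qualitative form of the De–Servedio decomposition of polynomials into nearly Gaussian pieces [3]; see also [10]. We prove what we need.

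Fix a nonprincipal ultrafilter on the set of lengths $n$. In Sections 4–6, all limits in $n$ are taken along it. Thus bounded sequences converge, and tight sequences converge in law. Proving (2) for every such ultrafilter proves it in the ordinary sense. We write $h\simeq h'$ if $\|h-h'\|_2\to0$.

### Kernels

An *index* is a pair $J=(j,i)\in[n]\times[q]$, and $j$ is its *site*. Put $\xi_J=\psi_i(Y_j)$. For a tensor $t$ of order $k$, define
$$\mathsf M(t)=\sum t(J_1,\dots,J_k)\,\xi_{J_1}\cdots\xi_{J_k},$$
where the sum is over tuples with distinct sites.

A *kernel* is a symmetric tensor that vanishes whenever a site is repeated. Every $h^{(m)}$ equals $\mathsf M(t)$ for a unique kernel $t$. With the Euclidean norm on tensors, $\|\mathsf M(t)\|_2^2\le k!\,\|t\|^2$, with equality for kernels. Burkholder's inequality and induction on $k$ give the standard bound $\|\mathsf M(t)\|_p\le K_{p,k}\|t\|$ for $p<\infty$, uniformly in $n$.

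Let $t\odot t'$ be the orthogonal projection of $t\otimes t'$ onto the kernels. This product is associative and commutative. Put $\delta(t)=\max_J\|t(J,\cdot)\|$. A bounded sequence of kernels of order $k\ge1$ is

* **diffuse** if $\delta(t)\to0$;
* **primitive** if it is diffuse and, for each $0<r<k$, its operator norm as an $(nq)^r\times(nq)^{k-r}$ matrix tends to zero.

Products of diffuse sequences are diffuse. The kernels of $g$ are diffuse, because Lemma 4 gives $\delta(t)^2\le\|t\|^2/\operatorname{orb}(C)$.

Let $\mathcal D_k$ be the space of diffuse sequences of order $k$, with inner product $\lim\langle t,t'\rangle$, modulo sequences of norm zero. It is a closed subspace of an ultraproduct of Hilbert spaces, so it is a Hilbert space.

**Lemma 6.** *Products of one or more primitive sequences span a dense subspace of $\mathcal D_k$.*

*Proof.* We use induction on $k$. Suppose $t\in\mathcal D_k$ is orthogonal to all such products. By induction, it is orthogonal to $u\odot v$ for all $u\in\mathcal D_r$ and $v\in\mathcal D_{k-r}$ with $0<r<k$.

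Suppose one of the matrices formed from $t$ has limiting operator norm $\sigma>0$. Let $u,v$ be its top unit singular vectors. Each is a contraction of $t$ with the other, divided by the singular value. Hence both are diffuse kernels. But $\langle t,u\odot v\rangle\to\sigma$, a contradiction.

So $t$ is primitive. It is then orthogonal to itself, and hence zero. ∎

Let $\mathsf a_J$ be formal differentiation with respect to $\xi_J$. For $J=(j,i)$, it acts at site $j$ by $\phi\mapsto\mathbb E_\mu[\psi_i\phi]$. For a kernel $t$ of order $k$, put
$$\mathsf A_t=\sum t(J_1,\dots,J_k)\,\mathsf a_{J_1}\cdots\mathsf a_{J_k}.$$
If $t'$ is a kernel of order $m\ge k$, then $\mathsf A_t\mathsf M(t')=\frac{m!}{(m-k)!}\mathsf M(t\otimes_kt')$, where $\otimes_k$ contracts $k$ pairs of indices. If $m<k$, the result is zero.

**Lemma 7.** *Let $t$ be primitive of order $k$, and let $t'$ be a bounded sequence of kernels of order $m$. Then*
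$$\mathsf M(t)\mathsf M(t')\simeq\mathsf M(t\odot t')+\mathsf A_t\mathsf M(t'),\qquad
\sum_J\mathsf a_J\mathsf M(t)\cdot\mathsf a_J\mathsf M(t')\simeq k\,\mathsf A_t\mathsf M(t').$$

*Proof.* Expand the first product. At each site shared by two monomials, write $\psi_i\psi_{i'}=1_{i=i'}+\zeta_{ii'}$, where $\zeta_{ii'}$ is bounded and has mean zero. Collect the terms in which $r$ shared sites contribute an indicator and $l$ contribute a $\zeta$.

This gives a multilinear polynomial in bounded mean-zero variables at distinct sites. Its $L^2$ norm is at most a constant times the Euclidean norm of the array
$$v(\mathbf T,\mathbf T',\mathbf U,\mathbf U')=\sum_{\mathbf S}t(\mathbf T,\mathbf S,\mathbf U)\,t'(\mathbf T',\mathbf S,\mathbf U').$$
Here $\mathbf S$ is an $r$-tuple, and $\mathbf T,\mathbf T'$ are $l$-tuples with the same sites.

If $l\ge1$, Cauchy–Schwarz gives $\|v\|^2\le q^l\delta(t)^2\|t'\|^2\to0$. If $l=0$ and $0<r<k$, then $\|v\|\to0$ by primitivity. The remaining terms have $l=0$ and $r\in\{0,k\}$. They are $\mathsf M(t\odot t')$ and $\mathsf A_t\mathsf M(t')$.

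The second expression has the same expansion with one indicator site marked. This multiplies each term by $r$. ∎

By Lemma 6 and Gram–Schmidt, there is an at most countable family of primitive sequences $(t_\alpha)_{\alpha\in A}$, of orders $k_\alpha$, with two properties.

* The variables $z_\alpha=\mathsf M(t_\alpha)$ are orthonormal in the limit.
* Every positive-order kernel of $g$ lies in the closed span of products of the $t_\alpha$.

For a finitely supported multi-index $\beta$, let $t^\beta$ be the product with $\beta_\alpha$ factors $t_\alpha$, and put $t^0=1$. Let $\mathrm{He}_\beta$ be the corresponding product of monic Hermite polynomials. Write $\mathsf A_\alpha=\mathsf A_{t_\alpha}$.

**Lemma 8.** *We have $\mathsf A_\alpha\mathsf M(t^\beta)\simeq\beta_\alpha\mathsf M(t^{\beta-e_\alpha})$ and $\mathsf M(t^\beta)\simeq\mathrm{He}_\beta(z)$.*

*Proof.* In a tensor product of diffuse kernels, the entries with a repeated site have vanishing total norm. So we may compute $\mathsf A_\alpha\mathsf M(t^\beta)$ from the plain tensor product. The result is a sum of contractions, one for each injection of the slots of $t_\alpha$ into the slots of that product.

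Suppose an injection sends $r\ge1$ slots into a factor $t_{\alpha'}$, with $r<k_\alpha$ or $r<k_{\alpha'}$. The contraction of these two tensors tends to zero by primitivity. By Cauchy–Schwarz, so does the full contraction.

The other injections match $t_\alpha$ with one whole factor $t_{\alpha'}$ of the same order. Each such factor contributes the coefficient $k_\alpha!\langle t_\alpha,t_{\alpha'}\rangle\to1_{\alpha=\alpha'}$. This proves the first claim.

Lemma 7 now gives
$$z_\alpha\mathsf M(t^\beta)\simeq\mathsf M(t^{\beta+e_\alpha})+\beta_\alpha\mathsf M(t^{\beta-e_\alpha}),$$
which is the Hermite recurrence. All these variables are bounded in every $L^p$ with $p<\infty$, so multiplication by $z_\alpha$ preserves $\simeq$. The second claim follows by induction. ∎

In particular, $\mathbb E\,\mathrm{He}_\beta(z)\to0$ for $\beta\ne0$. So $z$ converges, in moments and in law, to the standard Gaussian measure $\gamma$ on $\mathbb R^A$.

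### Profiles

For a polynomial $P=\sum p_\beta\mathrm{He}_\beta$, put $\hat P=\sum p_\beta\mathsf M(t^\beta)\in\mathcal S^{\otimes n}$. Then $\hat P\simeq P(z)$ and $\lim\|\hat P\|_2=\|P\|_{L^2(\gamma)}$. For $G\in L^2(\gamma)$, let $G^{(m)}$ be the part of its Hermite expansion with $\sum_\alpha k_\alpha\beta_\alpha=m$.

Call a sequence $h_n\in\mathcal S^{\otimes n}$ **regular** if $\|h_n^{(m)}\|_2\le K\rho^m$ for some $K$ and $\rho<1$ independent of $n$ and $m$. Say that it has **profile** $G$ if there are polynomials $P_i\to G$ in $L^2(\gamma)$ with
$$\lim_i\lim_n\|h-\hat P_i\|_2=0.$$

In that case $h^{(m)}$ has profile $G^{(m)}$. If $h$ is also regular, then $\|G^{(m)}\|_2\le K\rho^m$, and for every polynomial $P$ and every $a\ge0$,
$$\lim_n\sum_m m^a\|(h-\hat P)^{(m)}\|_2^2=\sum_m m^a\|(G-P)^{(m)}\|_2^2.\tag{3}$$
The right side tends to zero as $P$ runs through finite partial sums of the Hermite expansion of $G$. All derivatives $\partial^\beta G$ exist in $L^2(\gamma)$.

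By Lemma 4 and the choice of the $t_\alpha$, the sequence $g$ is regular and has a profile $F$ with
$$\mathbb E_\gamma F\ge\varepsilon>0.\tag{4}$$
Let $\mathcal O=\{\partial^\beta F\}$ be the countable family consisting of $F$ and all its derivatives.

## 5. Differentiation preserves covariance

The operator $\mathsf A_\alpha$ differentiates profiles, but it does not commute with sign changes. We replace it by a nearby operator that does.

**Lemma 9.** *Every $G\in\mathcal O$ is the profile of a regular covariant sequence.*

*Proof.* Let $h$ be regular and covariant, with profile $G$. It suffices to construct such a sequence for $\partial_\alpha G$. Write $t=t_\alpha$ and $k=k_\alpha$.

Split $\phi\in\mathcal S$ into its even and odd parts under reflection. With $\omega$ from (1), define
$$\mathsf b_i\phi=\mathbb E_\mu[\psi_i\phi_{\rm even}]+\mathbb E_\mu[\psi_i\phi_{\rm odd}]\,\omega .$$
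This operator commutes with reflection. Let $\mathsf b_{(j,i)}$ be $\mathsf b_i$ acting at site $j$, and put
$$\mathsf B=\sum t(J_1,\dots,J_k)\,\mathsf b_{J_1}\cdots\mathsf b_{J_k}.$$
Then $\mathsf B$ commutes with all sign changes, so $\mathsf Bh$ is covariant.

We have $\mathsf b_i=\mathsf a_i+\mathsf r_i$, where $\mathsf r_i\phi=\mathbb E_\mu[\psi_i\phi_{\rm odd}](\omega-1)$. The operator $\mathsf r_i$ kills constants and maps into $\operatorname{span}(\psi_1,\dots,\psi_q)$. Expand
$$\mathsf B=\sum_{l=0}^k\binom kl\mathsf R_l,\qquad\mathsf R_l=\sum_{\mathbf T,\mathbf S}t(\mathbf T,\mathbf S)\,\mathsf r_{\mathbf T}\,\mathsf a_{\mathbf S},$$
where $\mathbf T$ is an $l$-tuple and tuple subscripts denote products. Note that $\mathsf R_0=\mathsf A_\alpha$.

Let $h^{(m)}=\mathsf M(t')$. If $m<k$, then $\mathsf R_lh^{(m)}=0$. Otherwise $\mathsf R_lh^{(m)}=\frac{m!}{(m-k)!}\mathsf M(v)$ for a tensor $v$ of order $m-k+l\le m$. Each entry $v(\mathbf T'',\mathbf U)$ is a linear combination, with bounded coefficients, of the sums
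$$\sum_{\mathbf S}t(\mathbf T,\mathbf S)\,t'(\mathbf T',\mathbf S,\mathbf U),$$
where $\mathbf T$ and $\mathbf T'$ have the same sites as $\mathbf T''$. Cauchy–Schwarz gives
$$\|\mathsf R_lh^{(m)}\|_2\le K\,m^k\max_{\mathbf T}\|t(\mathbf T,\cdot)\|\;\|h^{(m)}\|_2,\tag{5}$$
with $K$ independent of $n$, $m$ and $h$.

The maximum in (5) is bounded for $l=0$, and is at most $\delta(t)\to0$ for $l\ge1$. Hence $\mathsf Bh$ is regular and $\mathsf Bh\simeq\mathsf A_\alpha h$.

By Lemma 8, $\mathsf A_\alpha\hat P\simeq\widehat{\partial_\alpha P}$ for every polynomial $P$. Apply (5) with $l=0$ to $h-\hat P$, and use (3). This shows that $\mathsf A_\alpha h$, and hence $\mathsf Bh$, has profile $\partial_\alpha G$. ∎

## 6. Boosting: proof of Theorem 1

Let $\mathcal H\subseteq\ell^2(A)$ be the Hilbert space with norm $\|u\|_{\mathcal H}^2=\sum_\alpha k_\alpha u_\alpha^2$. Write $DG=(\partial_\alpha G)_\alpha$. The Hermite expansion gives
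$$\mathbb E_\gamma\|DG\|_{\mathcal H}^2=\sum_m m\|G^{(m)}\|_2^2 .\tag{6}$$

### Gradient estimates

For $h\in\mathcal S^{\otimes n}$ we have $\partial h/\partial s_j=\sum_i\psi_i'(y_j)\,\mathsf a_{(j,i)}h$. So for a constant $L$ depending only on $\mathcal S$,
$$|\nabla h|^2\le L^2\sum_J(\mathsf a_Jh)^2,\qquad\mathbb E|\nabla h|^2\le L^2\sum_m m\|h^{(m)}\|_2^2 .\tag{7}$$

The same bounds hold, with another constant, for the space spanned by products of a bounded number of elements of $\mathcal S$. We apply this to $\hat P-P(z)$, which has bounded degree and tends to zero in $L^2$. The result is
$$\nabla\hat P\simeq\sum_\alpha\partial_\alpha P(z)\,\nabla z_\alpha.\tag{8}$$
For finitely supported $u$, (7) and Lemmas 7 and 8 give
$$\Big|\sum_\alpha u_\alpha\nabla z_\alpha\Big|^2\le L^2\sum_J\big(\mathsf a_J\langle u,z\rangle\big)^2\simeq L^2\|u\|_{\mathcal H}^2.\tag{9}$$
In particular, the left side is uniformly integrable.

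### The joint limit

With $(c,Y)$ as in Section 3, consider
$$\chi=c_1,\quad z=z(Y),\quad z'=z(cY),\quad v_\alpha=\nabla z_\alpha(Y),\quad v'_\alpha=c\,(\nabla z_\alpha)(cY).$$
The variables $\chi,z,z'$, together with all inner products among the $v_\alpha$ and $v'_\alpha$, form a countable tight family. Pass to their joint limit in law, keeping the same names. Both $z$ and $z'$ then have law $\gamma$.

The limiting inner products form a positive semidefinite array. At each sample point, realize it by vectors $v_\alpha,v'_\alpha$ in a Hilbert space. Apply (9) to rational $u$, at both $Y$ and $cY$. It shows that almost surely
$$Vu=\sum u_\alpha v_\alpha,\qquad V'u=\sum u_\alpha v'_\alpha$$
extend to operators on $\mathcal H$ of norm at most $L$. Every quantity used below depends only on the array.

**Lemma 10.** *For every $G\in\mathcal O$ and $u\in\mathcal H$:*

1. *$G(z')=\chi G(z)$ almost surely;*
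2. *$(V-V')\,DG(z)=0$ almost surely;*
3. *$\mathbb E\big(\langle u,z\rangle-\langle u,z'\rangle\big)^2\le\eta^{-1}\,\mathbb E\|(V-V')u\|^2$.*

*Proof.* By Lemma 9, there is a regular covariant sequence $h$ with profile $G$. Let $P$ be a finite partial sum of the Hermite expansion of $G$.

Since $h$ is covariant and $cY$ has the law of $Y$,
$$\|\hat P(cY)-c_1\hat P(Y)\|_2\le2\|h-\hat P\|_2.$$
In the limit, $\|P(z')-\chi P(z)\|_2\le2\|G-P\|_2$. Letting $P\to G$ proves part 1.

Differentiating the covariance relation gives $c\,(\nabla h)(cy)=c_1\nabla h(y)$. Hence
$$\|c\,(\nabla\hat P)(cY)-c_1\nabla\hat P(Y)\|_2\le2\|\nabla(h-\hat P)\|_2 .$$
Use (8) on the left, and (7), (3) and (6) on the right. In the limit,
$$\mathbb E\|V'DP(z')-\chi V DP(z)\|^2\le4L^2\,\mathbb E_\gamma\|D(G-P)\|_{\mathcal H}^2.$$
Letting $P\to G$ gives $V'DG(z')=\chi VDG(z)$. Part 1, applied to each $\partial_\alpha G$, gives $DG(z')=\chi DG(z)$. Together these prove part 2.

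For finitely supported $u$, part 3 is the limit of Lemma 5 with $U=\langle u,z\rangle$, using the uniform integrability in (9). Both sides are continuous in $u\in\mathcal H$. ∎

We need one more fact, which turns part 2 into a statement about deterministic vectors.

**Lemma 11.** *Let $\Phi=\sum_\beta\Phi_\beta\mathrm{He}_\beta$ take values in a separable Hilbert space. Suppose $\sum_\beta\rho^{-2|\beta|}\beta!\,\|\Phi_\beta\|^2<\infty$ for some $\rho\in(0,1)$. Then for $\gamma$-almost every $z$, the mean $\mathbb E_\gamma\Phi$ lies in the closed span of the vectors $\partial^\beta\Phi(z)$.*

*Proof.* Fix a finite set $A_0\subseteq A$, and write $z=(a,b)$ with $a\in\mathbb R^{A_0}$. For almost every $b$, the hypothesis makes $\Phi(\cdot,b)$ the image of an $L^2$ function under the Ornstein–Uhlenbeck operator with parameter $\rho$. By Mehler's formula, this function is entire.

Its Taylor series at $a$ shows that all its values lie in the stated closed span. Hence so does their Gaussian average $\mathbb E[\Phi\mid b]$. As $A_0$ increases to $A$, these averages converge to $\mathbb E_\gamma\Phi$ in $L^2$, and almost surely along a subsequence. ∎

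For $G\in\mathcal O$, the norms $\|G^{(m)}\|_2$ decay exponentially, and $|\beta|\le\sum k_\alpha\beta_\alpha$. So Lemma 11 applies both to $G$ and to the $\mathcal H$-valued function $DG$.

### Conclusion

Fix $G\in\mathcal O$ and put $u_G=\mathbb E_\gamma DG\in\mathcal H$. By part 2 of Lemma 10, all the vectors $\partial^\beta DG(z)=D\partial^\beta G(z)$ lie almost surely in the closed subspace $\ker(V-V')$. By Lemma 11, so does $u_G$. Part 3 of Lemma 10 now gives
$$\langle u_G,z\rangle=\langle u_G,z'\rangle\quad\text{almost surely.}\tag{10}$$

Let $M\subseteq\ell^2(A)$ be the closed span of the vectors $u_G$, for $G\in\mathcal O$. Then (10) holds for each $u\in M$.

By Gaussian integration by parts, the order-$m$ Wiener chaos component of $G\in\mathcal O$ has the symmetric coefficient tensor
$$\frac1{m!}\,\mathbb E_\gamma\big[\partial_{\alpha_1}\cdots\partial_{\alpha_m}G\big].$$
Fixing all indices but one gives a multiple of $u_{G'}$ for some $G'\in\mathcal O$. So this tensor lies in $M^{\otimes m}$. Consequently $G$ is an $L^2$ limit of polynomials in the variables $\langle u,z\rangle$ with $u\in M$. Therefore $G(z')=G(z)$ almost surely.

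Compare this with part 1 of Lemma 10. Almost surely,
$$(1-\chi)\,\partial^\beta F(z)=0\qquad\text{for every }\beta.$$
By (4) and Lemma 11, almost surely some $\partial^\beta F(z)$ is nonzero. Hence $\chi=1$ almost surely. This proves (2), and with it Theorem 1. ∎

## 7. Proofs of the corollaries

Let $W^\theta$ denote $W$ followed by an independent erasure of probability $\theta$. Its capacity is $(1-\theta)\operatorname{Cap}(W)$. If $W$ is log-concave, then so is $W^\theta$, since an erasure is equivalent to a zero gain.

**Proof of Corollary 2.** Affine-invariant codes, including extended primitive narrow-sense BCH codes, are doubly transitive. So are extended quadratic residue codes [9].

A binary cyclic code of odd prime length $n$ is invariant under $j\mapsto2j \pmod n$. This map fixes $0$, and its other orbits have size at least $\log_2n$. So Theorem 1 applies to these codes, which include the quadratic residue codes.

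For an unextended BCH code, apply Theorem 1 to its extension on $W^\theta$, with $\theta$ small and fixed. The error probability still vanishes conditionally on the added coordinate being erased, since that event has probability $\theta$. This conditional experiment can be simulated from the output of the unextended code on $W$.

For the block statement, choose $\epsilon_n\to0$ with $P_b/\epsilon_n\to0$, and break ties at random. By Markov's inequality, bitwise decoding makes at most $\epsilon_nn$ errors with probability $1-o(1)$, whichever codeword is sent. Intersect the code with a linear Gilbert–Varshamov code of distance greater than $2\epsilon_nn$ and codimension $o(n)$. The resulting subcode corrects these errors. ∎

**Proof of Corollary 3.** We first show that $\mathrm B=\mathrm{BSC}(p)$ is more capable than $\mathrm G=\mathrm G_p$ in the sense of [5]. That is, it has at least as much mutual information for every input law.

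For a symmetric channel $W$, let $\mathcal I_W(u)$ be the mutual information, in nats, when the input has mean $u$. Let $\kappa$ be the posterior mean of a uniform input. The function $\mathcal I_W$ is even, and
$$\mathcal I_W(u)=\mathcal I_W(0)-\mathbb E\,(1+u\kappa)\ln(1+u\kappa).$$
Since $\kappa$ has a symmetric law,
$$\mathcal I_W''(u)=-\phi_W(u^2),\qquad\phi_W(v)=\mathbb E\frac{\kappa^2}{1-v\kappa^2},\qquad\mathcal I_W'(1)=-\tfrac12D_{\rm KL}(W_{+}\|W_{-}).$$

Jensen's inequality gives $\phi_W'\ge\phi_W^2$, with equality for the BSC. So $1/\phi_{\rm G}-1/\phi_{\rm B}$ is nonincreasing. For $\Delta=\mathcal I_{\rm B}-\mathcal I_{\rm G}$, it follows that $\Delta''$ changes sign at most once on $[0,1)$, from negative to positive.

The choice of SNR makes the two divergences equal, so $\Delta'(0)=\Delta'(1)=0$. Hence $\Delta'\le0$ on $[0,1]$. Since $\Delta(1)=0$, we get $\Delta\ge0$. The same comparison holds between $\mathrm B^\theta$ and $\mathrm G^\theta$.

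Fix a small $\theta>0$. Theorem 1 and Fano's inequality show that the conditional entropy of $X$ given the output of $\mathrm G^\theta$ is $o(n)$. Replace $\mathrm G^\theta$ by $\mathrm B^\theta$ one coordinate at a time. Applying the comparison conditionally on the other outputs shows that this entropy never increases.

Now let $Y$ be the BSC output and $\mathcal E$ the erased set. For each fixed $\mathcal E$,
$$H(X\mid Y_{\mathcal E^c})\ge I(X;Y_{\mathcal E}\mid Y_{\mathcal E^c})\ge\sum_{j\in\mathcal E}I(X_j;Y_j\mid Y_{\sim j}).$$
Averaging over $\mathcal E$ and using transitivity gives $I(X_1;Y_1\mid Y_{\sim1})\to0$.

By concavity, $\mathcal I_{\rm B}(u)\ge(1-|u|)\,\mathcal I_{\rm B}(0)$. Therefore $\mathbb E\big(1-|\mathbb E[X_1\mid Y_{\sim1}]|\big)\to0$. This quantity is at least $2P_b$. ∎
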